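\documentclass{amsart}
\usepackage[hmargin=3.5cm,top=3cm,bottom=3cm,includehead]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\Sp{{\mathbb S}^{d-1}}
\def\BB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\EE{{\mathcal E}}
\def\KK{{\mathcal K}}
\def\OO{{\mathcal O}}
\def\TT{{\mathcal T}}
\def\UU{{\mathcal U}}
\def\VV{{\mathcal V}}
\def\DDD{{\mathscr D}}
\def\JJJ{{\mathscr J}}
\def\RRR{{\mathscr R}}
\def\SSS{{\mathscr S}}
\def\eps{{\varepsilon}}
\def\zz{{\mathbf z}}
\def\ZZ{{\mathbf Z}}
\def\one{{\mathbf 1}}
\def\bK{{\overline{\mathcal K}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\title{On the Boltzmann-Grad limit in a domain with thermal walls}
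\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ hard spheres in a bounded $C^1$ domain whose wall reflects the particles according to the Maxwell or the Cercignani-Lampis law, with an arbitrary continuous temperature profile. In the Boltzmann-Grad scaling, and on a short time interval as in Lanford's theorem, we show that the dynamics is well defined with overwhelming probability. We then derive the Boltzmann equation with the same boundary condition. The two results rest on a twisted weight for the BBGKY hierarchy, which is invariant under the collisions between spheres and strictly dissipated by the random reflections.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A rarefied gas is most often driven out of equilibrium by the vessel which contains it. Heat conduction, thermal creep and Couette flow are modelled by the Boltzmann equation together with a boundary condition through which the wall exchanges momentum and energy with the gas \cite{CIP}. This boundary value problem has been much studied, see for instance \cite{Guo,EGKM,Chen,Medina}. Its derivation from particles has lagged behind. The estimates in Lanford's theorem \cite{Lanford} use that every isolated group of particles conserves its kinetic energy, and a thermal wall destroys that property. Our purpose is to carry out this derivation.

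Consider $N$ spheres of diameter $\eps$ in $\R^d$, $d\ge2$, whose centers move in a bounded domain $\Omega$ of class $C^1$, with outward unit normal $n$. We fix $\alpha>0$ and we let $N\to\infty$ with
$$
N\eps^{d-1}=\alpha .
$$
The spheres fly freely between two \emph{events}, which are of two kinds. When two spheres with velocities $v,w$ touch along the direction $\omega\in\Sp$, their velocities become
\begin{equation}\label{eq:coll}
v':=v-((v-w)\cdot\omega)\omega,\qquad w':=w+((v-w)\cdot\omega)\omega .
\end{equation}
When a center reaches $x\in\partial\Omega$ with velocity $w$, it leaves with probability $1-\iota(x)$ with the specular velocity $\VV_xw:=w-2(w\cdot n)n$. With probability $\iota(x)$, it leaves with a random velocity of law $R(x,w,v)|v\cdot n|\,dv$ on $\{v\cdot n<0\}$. All these draws are made independently.

We assume that $\iota:\partial\Omega\to[0,1]$ is continuous, that $R\ge0$ is continuous on $\{x\in\partial\Omega,\ w\cdot n>0>v\cdot n\}$, and that
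\begin{equation}\label{eq:hypR}
\int_{v\cdot n<0}R(x,w,v)|v\cdot n|\,dv=1,\qquad
R(x,w,v)\le C_R\,e^{-\beta_R(|v|-\kappa|w|)_+^2},
\end{equation}
for some $C_R,\beta_R>0$ and $\kappa\in[0,1)$. No reciprocity law is required. The Maxwell condition with a continuous wall temperature $\theta(x)>0$ corresponds to
$$
R=(2\pi)^{-(d-1)/2}\theta^{-(d+1)/2}e^{-|v|^2/(2\theta)},\qquad \kappa=0 .
$$
For the Cercignani-Lampis kernel \cite{CL} with coefficients $r_\perp\in(0,1]$ and $r_\parallel\in(0,2)$, the bound $I_0(z)\le e^{|z|}$ on the Bessel function gives \eqref{eq:hypR} with $\kappa=\max(|1-r_\parallel|,\sqrt{1-r_\perp})$. Walls sliding tangentially are covered as well.

\subsection{The BBGKY hierarchy and the Boltzmann equation}

For $s\ge1$, we write $Z=(X,V)=(z_1,\dots,z_s)$, $z_i=(x_i,v_i)$, $|V|^2=\sum|v_i|^2$, and
$$
\DD_s:=\{X\in\Omega^s;\ |x_i-x_j|>\eps\ \ \forall\,i\ne j\},\qquad \OO_s:=\DD_s\times\R^{ds}.
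$$
The points of $\partial\DD_s$ where exactly one constraint is saturated form the \emph{wall faces} $x_i\in\partial\Omega$ and the \emph{contact faces} $x_j=x_i+\eps\omega$. We denote by $\Sigma_s^+$ (resp. $\Sigma_s^-$) the set of $Z$ such that $X$ lies on a face and $V$ points strictly out of (resp. into) $\DD_s$. The flux measure $d\xi$ on $\Sigma_s^\pm$ is
$$
|v_i\cdot n|\,dS(x_i)\,dv_i\prod_{k\ne i}dz_k
\quad\text{or}\quad
\eps^{d-1}|(v_i-v_j)\cdot\omega|\,d\omega\,dv_j\prod_{k\ne j}dz_k,
$$
according to the kind of face.

For a function $g$ on $\Sigma_s^+$, we define the following functions on $\Sigma_s^-$. On the wall face of the particle $i$, displaying only the variable $v_i$, we set
\begin{gather*}
\SSS g(v_i):=g(\VV_{x_i}v_i),\qquad
\DDD g(v_i):=\int R(x_i,w,v_i)\,g(w)\,(w\cdot n)_+\,dw,\\
\RRR g:=(1-\iota(x_i))\,\SSS g+\iota(x_i)\,\DDD g .
\end{gather*}
On the contact face of the pair $(i,j)$, we set $\JJJ g(v_i,v_j):=g(v_i',v_j')$. We extend $\RRR g$ and $\JJJ g$ by $0$ to the faces of the other kind. For a function $g$ on $\Sigma_{s+1}^+$, extended by $0$, we define on $\OO_s$
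\begin{align*}
\CC_s^-g&:=\alpha_s\sum_{i=1}^s\int((v_i-w)\cdot\omega)_+\,g(z_1,\dots,z_s,x_i+\eps\omega,w)\,d\omega\,dw,\\
\CC_s^+g&:=\alpha_s\sum_{i=1}^s\int((v_i-w)\cdot\omega)_+\,g(z_1,\dots,x_i,v_i',\dots,z_s,x_i-\eps\omega,w')\,d\omega\,dw,
\end{align*}
with $\alpha_s:=(N-s)\eps^{d-1}\le\alpha$. At least formally, the marginals $F_s$ of the law of the system solve the BBGKY hierarchy
$$
(\partial_t+V\cdot\nabla_X)F_s=(\CC_s^+-\CC_s^-)F_{s+1}\ \text{ in }\OO_s,\qquad
F_s=(\RRR+\JJJ)F_s\ \text{ on }\Sigma_s^- .
$$
We keep the same notations for $\eps=0$. In that case $\DD_s=\Omega^s$, $\alpha_s=\alpha$, there is no contact face, and $\CC_s^\pm$ act on functions defined on $\OO_{s+1}$. The Boltzmann equation then reads
\begin{equation}\label{eq:Bol}
\partial_tf+v\cdot\nabla_xf=(\CC_1^+-\CC_1^-)(f\otimes f),\qquad
f=\RRR f\ \text{ on }\Sigma_1^-,\qquad f(0)=f_0 .
\end{equation}

We fix a continuous probability density $f_0$ on $\Omega\times\R^d$ such that
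$$
f_0(x,v)\le C_0e^{-\beta_0|v|^2},\qquad C_0,\beta_0>0,
$$
and we start the particles from the law $\mathcal Z_N^{-1}f_0^{\otimes N}\one_{\OO_N}$, where $\mathcal Z_N$ is the normalizing constant. Let $\delta:=N\eps^d|B_1|\,\|\int f_0\,dv\|_{L^\infty}$, which tends to $0$. Integrating out one particle gives $(1-\delta)\mathcal Z_k\le \mathcal Z_{k+1}\le\mathcal Z_k$ for $k<N$. With a union bound, we obtain for $\delta\le1/2$ the classical estimate
\begin{equation}\label{eq:init}
(1-2s\delta)f_0^{\otimes s}\le F_s(0)\le(1-\delta)^{-s}f_0^{\otimes s}\quad\text{on }\OO_s .
\end{equation}

\subsection{Main results}

We denote by $t_1<t_2<\dots$ the times of the events, with $t_0:=0$, and by $t_\infty\in(0,\infty]$ their limit. We will see that grazing or simultaneous events almost surely do not occur, so that the dynamics is defined on $[0,t_\infty)$. In all the statements,
$$
T:=\frac{c}{1+\alpha},
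$$
where $c>0$ only depends on $\Omega$, $C_R,\beta_R,\kappa$ and $C_0,\beta_0$. Our first result is that the events do not accumulate.

\begin{theo}\label{theo-Life}
For $\eps$ small enough, $\PP(t_\infty\le T)\le\exp(-\frac12\eps^{-1/4})$.
\end{theo}

For specular or isothermal walls, one classically excludes accumulation with the help of an invariant Gibbs measure, see \cite{CIP}. No such explicit measure is available when the temperature varies. Mechanical systems with such walls and a fixed number of particles are studied in \cite{GKI}.

\smallskip
We denote by $F_s^\eps(t)$ the density of $(z_1(t),\dots,z_s(t))$ on the event $\{t<t_\infty\}$, extended by $0$ outside $\OO_s$. Our main result is the following.

\begin{theo}\label{theo-BG}
The Boltzmann equation \eqref{eq:Bol} has a mild solution $f$ on $[0,T]$, bounded by a Gaussian function of $v$, such that for any $s\ge1$ and any $t\in[0,T]$
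$$
\big\|F_s^\eps(t)-f(t)^{\otimes s}\big\|_{L^1((\Omega\times\R^d)^s)}\to0\quad\text{as }\eps\to0 .
$$
\end{theo}

Mild solutions are defined in Section~\ref{sec:Bol}. In particular, $f(t)$ is a probability density, and the empirical measure of the particles converges weakly to it in probability. We make no assumption of convexity on $\Omega$, of smallness on the variations of the temperature, or of compatibility on $f_0$.

Lanford's theorem is presented in \cite{Lanford,CIP,GST}. It was extended to all times for a small cloud in vacuum by Illner and Pulvirenti \cite{IP}, and to the whole lifespan of the Boltzmann solution, in the whole space and in the torus, by Deng, Hani and Ma \cite{DHM1,DHM2}. Specular walls belong to the classical framework of \cite{Lanford,CIP}, and Dolmaire \cite{Dolmaire} gave a complete quantitative treatment of the half-space. The closest result to ours is due to Le Bihan \cite{LeBihan}. It deals with a slab whose walls randomize the direction of the particles but preserve their speed, so that the energy is still conserved. Diffuse walls appear in \cite{CPW} for particles with random collisions. We also recall that they are considered in the doctoral thesis of N.~Catapano, which we have not been able to consult. We know of no published derivation from hard spheres with a wall that exchanges energy with the gas. We emphasize that $T$ is short, namely a fixed fraction of the mean free time when $\alpha\ge1$. We do not obtain the long time statement of \cite{DHM1,DHM2}, nor a rate of convergence.

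\smallskip
The two theorems follow from the construction of a supersolution of the hierarchy.

\begin{theo}\label{theo-Weight}
There exist $\eta,\beta,C>0$ and continuous functions $G_s=G_s^\eps>0$ on $[0,T]\times\R^{2ds}$ with the following properties, for any $\eps\ge0$ and $s\ge1$ such that $s\eps\le\eta$.

{\rm(a)} $G_s(0,Z)\ge(4C_0)^se^{-\beta_0|V|^2}$ and $G_s(t,Z)\le C^se^{-\beta|V|^2}$.

{\rm(b)} On $\Sigma_s^-$, we have $\JJJ G_s=G_s$ on the contact faces, while $\SSS G_s\le G_s$ and $\DDD G_s\le\frac12G_s$ on the wall faces.

{\rm(c)} $G_s$ is Lipschitz along each free flight in $\OO_s$, and almost everywhere along it
$$
(\partial_t+V\cdot\nabla_X)G_s\ge4\,(\CC_s^++\CC_s^-)G_{s+1}.
$$

{\rm(d)} $G_s^\eps\to G_s^0=(G_1^0)^{\otimes s}$ locally uniformly as $\eps\to0$.
\end{theo}

The idea comes from the twisted weights used by Fonte Sanchez and Mischler for the Voltage-Conductance equation \cite[Lemmas 2.1 and 3.1]{FSM}, and in \cite{CM,CGMM} for the kinetic Fokker-Planck equation. One multiplies a weight by a factor which is correlated with the transport field near the boundary. A nonlocal boundary condition then becomes dissipative, up to the $L^\infty$ norm, at the price of a controlled growth in the interior.

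For hard spheres, the twist must also survive an uncontrolled number of collisions. We take it of the form $\exp(\sum a(x_i)\cdot v_i)$, where $a$ points into the domain. This is a collision invariant for point particles, but not for spheres, whose centers are $\eps$ apart. We therefore replace $X$ by its image under a $1$-Lipschitz map which sends any two spheres in contact to the same point. That map is the proximal map \cite{Moreau} used in statistics under the name of convex clustering \cite{HJBV}. Its use as a twist seems to be new.

The construction only works for $s\le\eta/\eps$, whereas $N\simeq\eps^{1-d}$. We close the estimates by stopping the dynamics when a backward cluster, in the sense of \cite{APST}, becomes large. The passage to the limit follows Lanford's term by term argument.

\medskip
Section~\ref{sec:weight} contains the proof of Theorem~\ref{theo-Weight}. In Section~\ref{sec:particles}, we bound the marginals and their traces and we prove Theorem~\ref{theo-Life}. We solve the Boltzmann equation in Section~\ref{sec:Bol}. Section~\ref{sec:recoll} shows that recollisions are negligible for the limit hierarchy, and Theorem~\ref{theo-BG} is proved in Section~\ref{sec:conv}.

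\section{Twisted weights and growth estimates}\label{sec:weight}

\subsection{A contraction which glues the spheres in contact}

For $X\in\R^{ds}$, we denote by $P^s(X)=(P_1^s(X),\dots,P_s^s(X))$ the unique minimizer of
$$
Y\mapsto\frac12|Y-X|^2+\frac\eps2\sum_{i<j}|y_i-y_j| .
$$

\begin{lem}\label{lem:prox}
The map $P^s$ is $1$-Lipschitz for the Euclidean norm. Moreover,

{\rm(i)} $|P_i^s(X)-x_i|\le s\eps/2$;

{\rm(ii)} $P_i^s(X)=P_j^s(X)$ whenever $|x_i-x_j|\le\eps$;

{\rm(iii)} if $Y=P^{s+1}(X,x_*)$ with $x_*\in\R^d$, then $|(y_1,\dots,y_s)-P^s(X)|\le\eps\sqrt s/2$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:prox}]
We have $Y=P^s(X)$ if and only if
\begin{equation}\label{eq:EL}
x_i=y_i+\frac\eps2\sum_{k\ne i}e_{ik},\qquad 1\le i\le s,
\end{equation}
for some vectors $e_{ik}=-e_{ki}$ in the subdifferential of the norm at $y_i-y_k$. Thus $|e_{ik}|\le1$, which gives (i). For two solutions of \eqref{eq:EL}, the monotonicity of the subdifferential gives $(X-\tilde X)\cdot(Y-\tilde Y)\ge|Y-\tilde Y|^2$, whence the Lipschitz bound.

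Assume $y_i\ne y_j$, so that $e_{ij}=(y_i-y_j)/|y_i-y_j|$. By monotonicity again, $(e_{ik}-e_{jk})\cdot e_{ij}\ge0$ for $k\ne i,j$. Subtracting the equations \eqref{eq:EL} for $i$ and $j$, we get
$$
(x_i-x_j)\cdot e_{ij}\ge|y_i-y_j|+\eps>\eps,
$$
and (ii) follows. Last, the first $s$ equations \eqref{eq:EL} for $P^{s+1}$ say that $(y_1,\dots,y_s)$ is the image under $P^s$ of $(x_i-\frac\eps2e_{i,s+1})_{i\le s}$. The Lipschitz bound then gives (iii).
\end{proof}

\subsection{Construction of the weights}

\begin{proof}[Proof of Theorem~\ref{theo-Weight}]
We proceed in three steps.

\smallskip\noindent
{\sl Step 1. Definition.} We set $\beta_*:=\min(1,\beta_0/4,(1-\kappa)\beta_R/6)$. By dominated convergence, we may fix $A\ge1$ such that
\begin{equation}\label{eq:defA}
C_R\,e^{1/(2\beta_R)}\int_{w_1>0}e^{-(1-\kappa)\beta_*|w|^2+2|w|-Aw_1}\,w_1\,dw\le\frac12 .
\end{equation}
Because $n$ is continuous, there exists $a\in C_c^\infty(\R^d;\R^d)$ with $|a+An|\le1/2$ on $\partial\Omega$. Let $L\ge1$ bound both $|a|$ and its Lipschitz constant, and set
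$$
\eta:=\min(\beta_*,1/L,16/L^2),\qquad \lambda:=\log(4C_0)+L^2/(4\beta_*).
$$
We choose $C_1$ such that
$$
2e^{\lambda+2}|\Sp|\int(|v|+|w|)e^{-\beta_*|w|^2+L|w|}dw\le C_1(1+|v|^2),\quad\forall\,v\in\R^d .
$$
We put $\Lambda:=L+4\alpha C_1$ and $c:=\beta_*/\max(L,4C_1)$, so that $\Lambda T\le\beta_*\le1$. We finally define
\begin{equation}\label{eq:defG}
G_s(t,Z):=\exp\Big(s(\lambda+\Lambda t)-b_s(t)|V|^2+\sum_{i=1}^sa(P_i^s(X))\cdot v_i\Big),
\end{equation}
with $b_s(t):=2\beta_*-\Lambda t+s\eps$. We always have $b_s\ge\beta_*$ on $[0,T]$, and $b_s\le3\beta_*$ if $s\eps\le\eta$. The Young inequality gives (a) with $\beta:=\beta_*/2$, and (d) follows from Lemma~\ref{lem:prox}-(i).

\smallskip\noindent
{\sl Step 2. The boundary terms.} If $|x_i-x_j|=\eps$, then $P_i^s(X)=P_j^s(X)$. The function $G_s$ thus depends on $(v_i,v_j)$ only through $v_i+v_j$ and $|v_i|^2+|v_j|^2$, and it is invariant under \eqref{eq:coll}. This holds for every $s$.

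Now let $x_i\in\partial\Omega$. As a function of $v_i$, $G_s$ is proportional to
$$
g(v):=e^{-b|v|^2+a_i\cdot v},\qquad b\in[\beta_*,3\beta_*],\quad a_i:=a(P_i^s(X)),
$$
and $|a_i+An(x_i)|\le1/2+Ls\eps/2\le1$. In particular $a_i\cdot n\le0$. For $v\cdot n<0$, we get
$$
g(\VV_{x_i}v)=g(v)\,e^{2|v\cdot n|\,a_i\cdot n}\le g(v).
$$
For $v\cdot n<0<w\cdot n$, we also have
$$
g(v)\ge e^{-b|v|^2-|v|},\qquad g(w)\le e^{-b|w|^2+|w|-Aw\cdot n}.
$$
With $\varrho:=(|v|-\kappa|w|)_+$, we have $|v|\le\varrho+\kappa|w|$, and $|v|^2\le\varrho^2/(1-\kappa)+\kappa|w|^2$ by convexity. Since $b/(1-\kappa)\le\beta_R/2$, the bound \eqref{eq:hypR} yields
$$
\frac{R(x_i,w,v)\,g(w)}{g(v)}\le C_R\,e^{\varrho-\beta_R\varrho^2/2}\,e^{-(1-\kappa)b|w|^2+2|w|-Aw\cdot n}.
$$
As $\varrho-\beta_R\varrho^2/2\le1/(2\beta_R)$, we deduce $\DDD g\le g/2$ from \eqref{eq:defA}. This proves (b).

\smallskip\noindent
{\sl Step 3. The interior terms.} Because $P^s$ is $1$-Lipschitz, the last sum in \eqref{eq:defG} is Lipschitz along a free flight, with constant $L|V|^2$. Hence
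\begin{equation}\label{eq:transportG}
(\partial_t+V\cdot\nabla_X)\log G_s\ge s\Lambda+(\Lambda-L)|V|^2\ge4\alpha C_1(s+|V|^2).
\end{equation}
On the other hand, Lemma~\ref{lem:prox}-(iii) gives, for any $x_*$ and $w$,
$$
\log\frac{G_{s+1}(t,Z,x_*,w)}{G_s(t,Z)}\le\lambda+1-\beta_*|w|^2+L|w|-\eps|V|^2+\frac{L\eps\sqrt s}2|V| .
$$
The sum of the last two terms is at most $L^2s\eps/16\le1$. By the invariance under \eqref{eq:coll}, we may remove the primes in $\CC_s^+G_{s+1}$. We obtain
$$
(\CC_s^++\CC_s^-)G_{s+1}\le\alpha C_1(s+|V|^2)\,G_s,
$$
and (c) follows from \eqref{eq:transportG}.
\end{proof}

\section{A priori bounds and well-posedness for the particle system}\label{sec:particles}

\subsection{About the free flight}

We fix $t_*\in(0,T]$ and we define $\UU_s:=(0,t_*)\times\OO_s$,
$$
\Gamma_s^-:=((0,t_*)\times\Sigma_s^-)\cup(\{0\}\times\OO_s),\qquad
\Gamma_s^+:=((0,t_*)\times\Sigma_s^+)\cup(\{t_*\}\times\OO_s).
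$$
On $\Gamma_s^\pm$, we denote by $\mu$ the measure equal to $dt\,d\xi$ on the first piece and to $dZ$ on the second. A \emph{chord} is a maximal segment of free flight in $\UU_s$. It is \emph{regular} if it starts in $\Gamma_s^-$ and ends in $\Gamma_s^+$. For a point of $\UU_s\cup\Gamma_s^-$, we denote by $\pi$ the end of its chord.

For $\zz=(t,X,V)$, we set $\zz_\sigma:=(t-\sigma,X-\sigma V,V)$ and
$$
\tau(\zz):=\sup\{\sigma\le t;\ X-\sigma'V\in\DD_s\ \ \forall\,\sigma'\in(0,\sigma)\}.
$$
For $g$ on $\Gamma_s^-$, extended by $0$, and $q$ on $\UU_s$, we then define
$$
\TT[g,q](\zz):=g(\zz_\tau)+\int_0^\tau q(\zz_\sigma)\,d\sigma .
$$
The initial marginal $F_s(0)$ is seen as a function on $\Gamma_s^-$ which vanishes for $t>0$, while $\RRR g$ and $\JJJ g$ vanish for $t=0$. Theorem~\ref{theo-Weight}-(c) implies
\begin{equation}\label{eq:super}
\TT\big[G_s,\,4(\CC_s^++\CC_s^-)G_{s+1}\big]\le G_s .
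\end{equation}
We recall the proof of the following classical form of the Liouville theorem.

\begin{lem}\label{lem:flight}
Almost every point of $\UU_s$, of $\Gamma_s^-$ and of $\Gamma_s^+$ belongs to, starts or ends a regular chord. For $g,q\ge0$, the image under $\pi$ of $g\,d\mu+q\,dt\,dZ$ is $\TT[g,q]\,d\mu$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:flight}]
Fix $V$ and let $p(t,X):=X-tV$. The boundary of $(0,t_*)\times\DD_s$ is contained in the $C^1$ hypersurfaces $\{t=0\}$, $\{t=t_*\}$, $\{x_i\in\partial\Omega\}$ and $\{|x_i-x_j|=\eps\}$. Any two of them have independent normals where they meet. On each of them, the Jacobian of $p$ is the density of $\mu$ with respect to the surface measure. By the area formula, for almost every $y\in\R^{ds}$ the line $p^{-1}(y)$ avoids the pairwise intersections and the tangency points. All its chords are then regular.

By the area formula again, the measures $\mu_{|\Gamma_s^-}$, $\mu_{|\Gamma_s^+}$ and $dt\,dZ$ are the integrals in $dy\,dV$ of, respectively, the counting measure of the starting points of these chords, that of their ends, and $dt$ along them. Both claims follow.
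\end{proof}

The collisions and the specular reflections preserve $d\xi$, and the random reflections preserve absolute continuity. Using Lemma~\ref{lem:flight} with $s=N$, which holds for any $t_*>0$, we see by induction on $k$ that the states just before and just after the $k$-th event have densities with respect to $dt\,d\xi$. Thus, almost surely, each event is a single non grazing contact and none occurs at time $t_*$. The system has a density on $\{t_*<t_\infty\}$, and its law is exchangeable.

We write $[s]:=\{1,\dots,s\}$ and $\ZZ_s(t):=(t,z_1(t),\dots,z_s(t))$. Among the times smaller than $t_\infty$, we distinguish
\begin{itemize}
\item the set $\EE_s$ made of $t_*$ and of the events before $t_*$ which only involve particles of $[s]$;
\item for $j>s$, the set $\EE_{s,j}$ of the collisions before $t_*$ between $j$ and a particle of $[s]$.
\end{itemize}
For $t\in\EE_s$, we have $\ZZ_s(t-)\in\Gamma_s^+$.

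\begin{lem}\label{lem:jumps}
Let $\Theta_I(t)\ge0$, $I\subset[N]$, be determined by the history before the time $t$ and be equivariant under relabelling. Define a measure $h_s$ on $\Gamma_s^+$ by
\begin{equation}\label{eq:defh}
\int\varphi\,dh_s:=\E\sum_{t\in\EE_s}\Theta_{[s]}(t)\,\varphi(\ZZ_s(t-)).
\end{equation}
If $h_s$ and $h_{s+1}$ have densities with respect to $\mu$, denoted in the same way, then for any $\psi\ge0$
\begin{align*}
\E\sum_{t\in\EE_s,\ t<t_*}\Theta_{[s]}(t)\,\psi(\ZZ_s(t+))&=\int_{\Gamma_s^-}\psi\,(\RRR+\JJJ)h_s\,d\mu,\\
\E\sum_{j>s}\sum_{t\in\EE_{s,j}}\Theta_{[s]\cup\{j\}}(t)\,\psi(\ZZ_s(t\pm))&=\int_{\UU_s}\psi\,\CC_s^\pm h_{s+1}\,dt\,dZ .
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:jumps}]
For the first identity, we condition each event on the history before it. We then use the reflection law, and the invariance of $d\xi$ under $\VV_x$ and \eqref{eq:coll}. For the second one, exchangeability reduces the sum over $j$ to $N-s$ times the term $j=s+1$. That term is an integral against $h_{s+1}\,dt\,d\xi$ over the contact faces $x_{s+1}=x_i+\eps\omega$, $i\le s$. The expression of $d\xi$ gives $\CC_s^-$ directly. It gives $\CC_s^+$ after the change of variables $(v_i,w,\omega)\mapsto(v_i',w',-\omega)$.
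\end{proof}

\subsection{A bound on the backward clusters}

We attach to each particle a set $B_i(t)\subset[N]$, left continuous in time. Initially $B_i(0)=\{i\}$, and just after a collision between $i$ and $j$ both $B_i$ and $B_j$ are replaced by $B_i\cup B_j$. We write $B_I:=\bigcup_{i\in I}B_i$ and
$$
m:=\lfloor\eps^{-1/4}\rfloor .
$$
From now on, $\eps$ is so small that $m\ge2$, $m^2\eps\le\eta$, $m^2<N$ and $\delta\le1/2$.

\begin{prop}\label{prop:apriori}
The measures \eqref{eq:defh} associated with $\Theta_I(t):=2^{|B_I(t)|}\one_{|B_I(t)|\le m^2}$ satisfy $h_s\le G_s\,d\mu$ for any $s\le m^2$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Let $h_s^k$ be associated with $\Theta_I^k(t):=\Theta_I(t)\one_{t\le t_k}$. We have $h_s^0=0$, and $h_s^k=0$ for $s>m^2$. We assume the bound for the $h_s^{k-1}$ and we prove it for the $h_s^k$.

Take $t\in\EE_s$ with $t\le t_k$. Let $\sigma$ be the last event before $t$ which involves a particle of $[s]$, with $\sigma:=0$ if there is none. Then $\sigma\le t_{k-1}$ and $\ZZ_s(t-)=\pi(\ZZ_s(\sigma+))$, and different times $t$ give different times $\sigma$. Moreover,
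$$
B_{[s]}(t)=
\begin{cases}
[s]&\text{if }\sigma=0,\\
B_{[s]}(\sigma)&\text{if }\sigma\in\EE_s,\\
B_{[s]\cup\{j\}}(\sigma)&\text{if }\sigma\in\EE_{s,j}.
\end{cases}
$$
In the three cases, $\Theta^k_{[s]}(t)$ is thus bounded by $2^s$, $\Theta^{k-1}_{[s]}(\sigma)$ and $\Theta^{k-1}_{[s]\cup\{j\}}(\sigma)$ respectively. We sum over all the possible $\sigma$ and we use Lemmas~\ref{lem:jumps} and~\ref{lem:flight}. We get
$$
h_s^k\le\TT\big[2^sF_s(0)+(\RRR+\JJJ)h_s^{k-1},\ \CC_s^+h_{s+1}^{k-1}\big]\,d\mu .
$$
By \eqref{eq:init} and Theorem~\ref{theo-Weight}-(a),(b), the first argument is at most $G_s$. The second one is at most $\CC_s^+G_{s+1}$, so that $h_s^k\le G_s\,d\mu$ by \eqref{eq:super}. We conclude by monotone convergence as $k\to\infty$.
\end{proof}

Let $\zeta$ be the time of the first collision which produces a set $B_i$ with more than $m$ elements, and $\zeta:=t_\infty$ if there is no such collision. For $t\le\zeta$, $t<t_\infty$, we have $|B_I(t)|\le m|I|$.

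\begin{proof}[Proof of Theorem~\ref{theo-Life}]
We take $t_*=T$. By Theorem~\ref{theo-Weight}-(a), the integrals of $G_1$ and $G_2$ against $\mu$ are bounded by a constant $C_2$ independent of $\eps$. An event at a time $t\le\zeta$, $t<T$, involves a set $I$ of one or two particles with $|B_I(t)|\le2m\le m^2$. By Proposition~\ref{prop:apriori} and exchangeability, the expected number of such events is at most $(N+N^2)C_2$. They are thus almost surely finitely many.

On $\{\zeta\le T\}$, the time $\zeta$ is therefore almost surely that of a collision, before $T$, of a pair $\{i,j\}$ with $m<|B_{\{i,j\}}(\zeta)|\le2m$. For that pair, $\Theta_{\{i,j\}}(\zeta)\ge2^m$. Using Proposition~\ref{prop:apriori} again, we obtain
\begin{equation}\label{eq:zeta}
\PP(\zeta\le T)\le N^2\,2^{-m}C_2\le\exp(-\tfrac12\eps^{-1/4})
\end{equation}
for $\eps$ small enough. We conclude because $\zeta\le t_\infty$.
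\end{proof}

\subsection{The hierarchy for the stopped dynamics}

For a family $g=(g_s)$ of functions on the sets $\Gamma_s^+$, we define pointwise
\begin{equation}\label{eq:defK}
\begin{aligned}
(\KK g)_s&:=\TT\big[\RRR g_s,\ (\CC_s^+-\CC_s^-)g_{s+1}\big],\\
(\bK g)_s&:=\TT\big[\RRR g_s,\ (\CC_s^++\CC_s^-)g_{s+1}\big],
\end{aligned}
\end{equation}
as well as $u_s^{\rm in}:=\TT[F_s(0),0]$. The operator $\bK$ is positive and $|\KK g|\le\bK|g|$. For $s\eps\le\eta$, \eqref{eq:super} gives $u_s^{\rm in}\le G_s$ and $(\bK G)_s\le G_s$. Lemma~\ref{lem:flight} and the changes of variables of Lemma~\ref{lem:jumps} give the crude bound
\begin{equation}\label{eq:KL1}
\|(\bK g)_s\|_{L^1(\mu)}\le\|g_s\|_{L^1(\mu)}+2N\|g_{s+1}\|_{L^1(\mu)} .
\end{equation}
In particular, $\KK$ and $\bK$ respect equality almost everywhere. We denote by $\BB_s$ the set of the $\zz\in\Gamma_s^+$ such that $\zz_\tau$ lies on a contact face, that is, which come from a recollision.

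Let $u_s$ be the measure \eqref{eq:defh} associated with $\Theta_I(t):=\one_{t\le\zeta}$. For $s\le m$, Proposition~\ref{prop:apriori} shows that it has a density, with
\begin{equation}\label{eq:ubound}
0\le u_s\le G_s .
\end{equation}

\begin{prop}\label{prop:hier}
For $s<m$, we have almost everywhere on $\Gamma_s^+$
\begin{equation}\label{eq:hier}
u_s=u_s^{\rm in}+(\KK u)_s+r_s-e_s,
\end{equation}
where $0\le r_s\le G_s\one_{\BB_s}$, $e_s\ge0$ and $\|e_s\|_{L^1(\mu)}\le\PP(\zeta\le T)$.\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:hier}]
Let $\varphi\ge0$ be bounded on $\Gamma_s^+$, extended by $0$, and set $\psi:=\varphi\circ\pi$. Let $\sigma_0:=0$, and let $\sigma_1<\dots<\sigma_p$ be the events $\sigma\le\zeta$, $\sigma<t_*$, which involve a particle of $[s]$. For $l<p$, the number $\psi(\ZZ_s(\sigma_l+))$ equals $\varphi(\ZZ_s(\sigma_{l+1}-))$ if $\sigma_{l+1}\in\EE_s$, and $\psi(\ZZ_s(\sigma_{l+1}-))$ otherwise. For $l=p$, it equals $\varphi(\ZZ_s(t_*))$ if $t_*\le\zeta$, and $\psi(\ZZ_s(\zeta+))$ otherwise. Summing over $l$, we get
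\begin{align*}
\sum_{t\in\EE_s,\,t\le\zeta}\varphi(\ZZ_s(t-))
={}&\psi(\ZZ_s(0))+\sum_{t\in\EE_s,\,t\le\zeta,\,t<t_*}\psi(\ZZ_s(t+))-\one_{\zeta<t_*}\psi(\ZZ_s(\zeta+))\\
&+\sum_{j>s}\sum_{t\in\EE_{s,j},\,t\le\zeta}\big[\psi(\ZZ_s(t+))-\psi(\ZZ_s(t-))\big].
\end{align*}
Each sum is integrable by \eqref{eq:ubound}. We take the expectation and we use Lemmas~\ref{lem:jumps} and~\ref{lem:flight}. This gives \eqref{eq:hier} with $r_s:=\TT[\JJJ u_s,0]$ and
$$
\int\varphi\,de_s:=\E\big[\one_{\zeta<t_*}\psi(\ZZ_s(\zeta+))\big].
$$
The measure $e_s$ has a density because all the other terms have one. The bound on $r_s$ follows from \eqref{eq:ubound}, $\JJJ G_s\le G_s$ and \eqref{eq:super}.
\end{proof}

\section{Existence result for the Boltzmann equation}\label{sec:Bol}

In this section and in the next one, $\eps=0$ and $G=G^0$. The result of this section is of a classical nature, see \cite{Guo,Chen}, but we need a solution which is defined pointwise.

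A \emph{one particle state} is a point $(t,x,v)$ with $t\in(0,T]$ and $(x,v)\in\OO_1\cup\Sigma_1^+$. Its \emph{curve} $\gamma(\sigma)$, $0\le\sigma\le t$, is the billiard path which starts from $x$ with velocity $-v$ and is reflected specularly at $\partial\Omega$. The state is \emph{proper} if $v\ne0$, if $\gamma$ meets $\partial\Omega$ only transversally and finitely many times, and if $\gamma(t)\in\Omega$. Its \emph{bounces} are the times $\sigma\in(0,t)$ such that $\gamma(\sigma)\in\partial\Omega$. The proper states form a relatively open set.

Being proper only depends on the chord which contains or ends at the state. We say that a family of chords is \emph{null} if its union has zero Lebesgue measure. For regular chords, Lemma~\ref{lem:flight} shows that this amounts to saying that their starting points, or their ends, form a $\mu$-null set.

\begin{lem}\label{lem:proper}
The chords which are not proper form a null family.
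\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:proper}]
For $\zz\in\Gamma_1^+$ such that $\zz_\tau\in(0,t_*)\times\Sigma_1^-$, let $\Psi(\zz)\in\Gamma_1^+$ be the specular image of $\zz_\tau$. By Lemma~\ref{lem:flight}, $\Psi$ is injective and preserves $\mu$, and almost every orbit either is infinite or stops in $\{0\}\times\OO_1$ after regular chords. The set $\mathcal A$ of the points with an infinite orbit and $|v|\le r$ has finite measure, and $\Psi(\mathcal A)\subset\mathcal A$. Hence $\Psi(\mathcal A)=\mathcal A$ up to a null set, and $\int_{\mathcal A}t\circ\Psi\,d\mu=\int_{\mathcal A}t\,d\mu$. Because $\Psi$ strictly decreases $t$, we get $\mu(\mathcal A)=0$ for any $r$.
\end{proof}

\begin{prop}\label{prop:Bol}
There exists a unique Borel function $f$ on the one particle states, with $|f|\le G_1$ and $f=0$ at the states which are not proper, such that
\begin{equation}\label{eq:mild}
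f=\TT\big[f_0+\RRR f,\ (\CC_1^+-\CC_1^-)(f\otimes f)\big]
\end{equation}
at every proper state, where $t_*=T$. We call it the mild solution of \eqref{eq:Bol}.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:Bol}]
Let $\|g\|:=\sup|g|/G_1$. Given $g$ with $\|g\|\le1$, we define $h:=0$ at the states which are not proper, and at the other ones
$$
h=\TT\big[f_0+(1-\iota)\SSS h+\iota\DDD g,\ (\CC_1^+-\CC_1^-)(g\otimes g)\big].
$$
This determines $h$ by induction on the number of bounces. We have $G_2=G_1\otimes G_1$, so that the same induction, together with Theorem~\ref{theo-Weight} and \eqref{eq:super}, gives $\|h\|\le1$.

For two functions with $\|g-\tilde g\|=D$, the terms $\DDD g$ differ by at most $DG_1/2$. The collision terms differ by at most $2D(\CC_1^++\CC_1^-)G_2$. The same induction thus gives $\|h-\tilde h\|\le D/2$, and the Banach fixed point theorem applies.
\end{proof}

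\section{Absence of recollisions in the limit hierarchy}\label{sec:recoll}

A \emph{state} is a point $\zz=(t,z_1,\dots,z_s)$, with $s\ge1$ and $t\in(0,t_*]$, such that each $(t,z_i)$ is a one particle state. Several particles may have the same position. Two proper one particle states with the same time $t$ are \emph{compatible} if they have no bounce in common and if their curves satisfy $\gamma(\sigma)\ne\tilde\gamma(\sigma)$ for all $\sigma\in(0,t]$. A state is \emph{generic} if its particles are proper and pairwise compatible.

We define $\KK_0$, $\bK_0$ and $u_0^{\rm in}$ at the generic states by the formulas \eqref{eq:defK} with $\eps=0$, and with $f_0^{\otimes s}$ in place of $F_s(0)$. We set them to $0$ at the other states. Thus $\bK_0$ is a positive kernel and $\bK_0G\le G$. It leads from a generic state $\zz$ to its \emph{successors}, which are of two types.
\begin{itemize}
\item If $\tau<t$, exactly one particle of $\zz_\tau$ is on the wall. There is one specular successor, and there are diffuse successors indexed by $w$.
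\item There are gain and loss successors, with one more particle, indexed by $\sigma\in(0,\tau)$, $i$, $\omega$ and $w$.
\end{itemize}
The specular successor is generic and has one bounce less than $\zz$. We say that a generic state is \emph{good} if $\bK_0^k(\zz,\cdot)$ is carried by the generic states for any $k\ge1$. Almost every successor of a good state is good.

\begin{lem}\label{lem:series}
We have $\bK_0^kG\to0$ pointwise as $k\to\infty$. At any good state with $s$ particles, and for any $k\ge1$,
\begin{equation}\label{eq:serieslim}
\Big|f^{\otimes s}-\sum_{l<k}\KK_0^lu_0^{\rm in}\Big|\le\bK_0^kG .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:series}]
The sequence $\bK_0^kG$ decreases to a function $h$, and $h=\bK_0h$ by dominated convergence. Let $M:=\sup h/G\le1$. We claim that $h\le MG/2$ at any generic state, and we argue by induction on its total number of bounces. The induction hypothesis at the specular successor and Theorem~\ref{theo-Weight}-(b) give $\RRR h\le MG/2$ at $\zz_\tau$, when $\tau<t$. Since $(\CC^++\CC^-)h\le M(\CC^++\CC^-)G$, the claim follows from \eqref{eq:super}. As $h=0$ at the other states, we get $M=0$.

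At a generic state, \eqref{eq:mild} shows that each factor of $f^{\otimes s}(\zz_\sigma)$ is absolutely continuous on $[0,\tau)$. The product rule gives
$$
f^{\otimes s}=u_0^{\rm in}+\KK_0\big((f^{\otimes r})_{r\ge1}\big).
$$
At a good state we may iterate this identity, and we use $|f^{\otimes r}|\le G_r$ for the remainder.
\end{proof}

\begin{lem}\label{lem:geom}
Fix $x\in\bar\Omega$ and a proper one particle state with time $t$ and curve $\tilde\gamma$. The velocities $v$ such that $(t,x,v)$ is proper and not compatible with it form a null set.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:geom}]
Write $v=re$ with $|e|=1$. The curve of $(t,x,v)$ is $\sigma\mapsto\gamma_e(r\sigma)$, where $\gamma_e$ is the billiard path with unit speed, continued as long as its reflections are transversal and do not accumulate. It consists of countably many segments.

Suppose that $\gamma_e$ and $\tilde\gamma$ share a nondegenerate piece of segment. By reversibility, $\pm e$ is then the direction of a segment of one of the finitely many billiard paths issued from the segments of $\tilde\gamma$, in either orientation. This only occurs for countably many $e$, which form a null set since $d\ge2$.

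For any other $e$, a segment of $\gamma_e$ and a segment of $\tilde\gamma$ meet in at most one point. Because $\tilde\gamma$ has a nonzero speed, there are only countably many pairs $(\ell,\sigma)$ with $\gamma_e(\ell)=\tilde\gamma(\sigma)$. There are also countably many pairs $(\ell,\sigma)$ made of a bounce of $\gamma_e$ and a bounce of $\tilde\gamma$. Incompatibility forces $r=\ell/\sigma$ for one of these pairs with $\sigma>0$. We conclude by using polar coordinates.
\end{proof}

\begin{prop}\label{prop:good}
For any $s\ge1$, the state $(t_*,Z)$ is good for almost every $Z\in\OO_s$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
Let $\nu_0$ be the Lebesgue measure on these states and $\nu_{k+1}:=\nu_k\bK_0$. Only the null sets of these measures matter. We prove the two following properties by induction on $k$.

\smallskip
$(A_k)$ For any label $i$ and any null family of chords, the states whose particle $i$ is carried by a chord of the family form a $\nu_k$-null set.

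$(B_k)$ The measure $\nu_k$ is carried by the generic states.

\smallskip\noindent
The proposition follows from the properties $(B_k)$. By Lemma~\ref{lem:proper}, $(A_k)$ implies that all the particles are almost surely proper, so that $(B_k)$ reduces to the compatibility of the pairs. For $k=0$, the two properties follow from Lemmas~\ref{lem:flight} and~\ref{lem:geom}. We now assume them at the rank $k$.

\smallskip\noindent
{\sl Step 1. Proof of $(A_{k+1})$.} A particle whose velocity is not modified stays on the same chord. For a particle which hits the wall, the starting point of its chord has an absolutely continuous law with respect to $dt\,d\xi$. The same is then true of the end of its new chord. Indeed, the specular reflection preserves $d\xi$, and the diffuse one draws $w$ with a density.

For a gain or a loss successor, $\sigma$ is drawn with a density along the chord of the particle $i$. The law of $(t-\sigma,x_i-\sigma v_i,v_i,w,\omega)$ is thus absolutely continuous. Since \eqref{eq:coll} preserves the Lebesgue measure,
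\begin{equation}\label{eq:acpair}
(t-\sigma,\,x_i-\sigma v_i,\,v_i',\,w')\ \text{ has an absolutely continuous law}.
\end{equation}
This gives $(A_{k+1})$ for the particle $i$ and for the new one.

\smallskip\noindent
{\sl Step 2. Proof of $(B_{k+1})$.} The specular successor is generic, and two particles whose velocities are not modified remain compatible.

Consider a pair in which exactly one particle receives a new velocity. We fix the parent state and, for a gain or a loss successor, $\sigma$ and $i$. The position of that particle and the curve of the other one are then fixed, and the new velocity has an absolutely continuous law. This is clear when it is $w$. When it is $v_i'$ or $w'$, we replace $dw$ by a Gaussian measure centered at $v_i$. The vectors $v_i'-v_i$ and $w'-v_i$ are the projections of $w-v_i$ on $\omega$ and on $\omega^\perp$. Their laws are rotation invariant and their lengths have densities, so that they are absolutely continuous. Lemma~\ref{lem:geom} shows that the pair is almost surely compatible.

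The only remaining pair is made of the two colliding particles of a gain successor. For that pair, we use \eqref{eq:acpair}, the Fubini theorem and Lemma~\ref{lem:geom}.
\end{proof}

\section{Convergence in the Boltzmann-Grad asymptotic}\label{sec:conv}

We now display the dependence on $\eps$. Let $\zz$ be a generic state with $s$ particles. A sequence $\zz^\eps\in\Gamma_s^{+,\eps}$, defined for $\eps$ small, is \emph{admissible} for $\zz$ if $\zz^\eps\to\zz$ and
$$
(x_i^\eps-x_j^\eps)\cdot(v_i^\eps-v_j^\eps)\le0\quad\text{whenever } i\ne j \text{ and } x_i=x_j .
$$
For families of Borel functions, we write $g^\eps\rightsquigarrow g$ if the two following conditions hold. First, for each fixed $s$, $|g_s^\eps|\le G_s^\eps$ when $\eps$ is small. Second, $g^\eps(\zz^\eps)\to g(\zz)$ for any good state $\zz$ and any sequence which is admissible for it.

\begin{lem}\label{lem:conv}
We have $G^\eps\rightsquigarrow G^0$, $u_\eps^{\rm in}\rightsquigarrow u_0^{\rm in}$ and $G^\eps\one_{\BB^\eps}\rightsquigarrow0$. If $g^\eps\rightsquigarrow g$, then $\KK_\eps g^\eps\rightsquigarrow\KK_0g$ and $\bK_\eps g^\eps\rightsquigarrow\bK_0g$.
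\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:conv}]
The bounds by $G^\eps$ were obtained after \eqref{eq:defK}. Let $\zz$ be good and let $\zz^\eps$ be admissible for it. We write $\tau=\tau(\zz)$ and $\tau^\eps=\tau(\zz^\eps)$.

\smallskip\noindent
{\sl Step 1. The backward flight.} If $x_i\ne x_j$, compatibility shows that these two particles remain at a positive distance along $\zz_\sigma$, $0\le\sigma\le\tau$. The same holds along $\zz^\eps_\sigma$, uniformly for $\eps$ small and on a slightly larger interval. If $x_i=x_j$, then $v_i\ne v_j$, and admissibility shows that their distance increases strictly along $\zz^\eps_\sigma$.

The flight $\zz_\sigma$ touches the wall only transversally, and only at $\sigma=0$ or $\sigma=\tau$. It follows that $\tau^\eps\to\tau$. Moreover, for $\eps$ small, $\zz^\eps_{\tau^\eps}$ belongs to $\{0\}\times\OO_s$ if $\tau=t$, and to the same wall face as $\zz_\tau$ if $\tau<t$. In particular $\zz^\eps\notin\BB^\eps$. The first three claims follow, thanks to Theorem~\ref{theo-Weight}-(d), \eqref{eq:init} and the continuity of $f_0$.

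\smallskip\noindent
{\sl Step 2. The successors.} The quantity $\KK_\eps g^\eps(\zz^\eps)$ is made of a specular term, of an integral over $w$, and of integrals over $(\sigma,\omega,w)$. By Step 1 and the continuity of $n$, $\iota$ and $R$, the coefficients in front of $g^\eps$ converge almost everywhere to those of $\KK_0$. Where the limit coefficient vanishes, the integrand tends to $0$ because $g^\eps$ is bounded.

Elsewhere, for almost every value of the parameters, the successor $\zz'$ of $\zz$ is good. We check that the points at which $g^\eps$ is evaluated form an admissible sequence for $\zz'$. For a wall successor, the limit positions are distinct and the new velocity is strictly outgoing. For a gain or a loss successor, the particles of $\zz_\sigma$ occupy distinct points of $\Omega$. For $\eps$ small, the added sphere thus has its center in $\Omega$ and only touches the sphere $i$. These two spheres approach each other by the definition of $\CC_s^\pm$.

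The integrands thus converge almost everywhere. By \eqref{eq:hypR}, Theorem~\ref{theo-Weight}-(a) and the conservation of energy in \eqref{eq:coll}, they are bounded by a constant times $(1+|w|)e^{-\beta|w|^2}$. We conclude by dominated convergence. The proof for $\bK_\eps$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo-BG}]
For $t=0$, the result follows from \eqref{eq:init}. We fix $t_*\in(0,T]$ and two integers $s,k\ge1$, and we take $\eps$ so small that $s+k<m$. We denote by $\|\cdot\|_1$ the norm of $L^1((\Omega\times\R^d)^s)$ at time $t_*$, the functions being extended by $0$.

\smallskip\noindent
{\sl Step 1. The truncated expansion.} Iterating \eqref{eq:hier} $k$ times and using \eqref{eq:ubound}, we get almost everywhere on $\Gamma_s^+$
\begin{equation}\label{eq:trunc}
\Big|u^\eps-\sum_{l<k}\KK_\eps^lu_\eps^{\rm in}\Big|
\le\bK_\eps^kG^\eps+\sum_{l<k}\bK_\eps^l(G^\eps\one_{\BB^\eps})+\sum_{l<k}\bK_\eps^le^\eps .
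\end{equation}
By \eqref{eq:KL1}, Proposition~\ref{prop:hier} and \eqref{eq:zeta}, the last sum satisfies
$$
\Big\|\sum_{l<k}\bK_\eps^le^\eps\Big\|_1\le k(1+2N)^k\exp(-\tfrac12\eps^{-1/4})\to0 .
$$

\smallskip\noindent
{\sl Step 2. The limit $\eps\to0$.} By Proposition~\ref{prop:good}, almost every state $(t_*,Z)$ is good and has distinct positions. The constant sequence is admissible for such a state. Lemma~\ref{lem:conv} thus gives, almost everywhere at time $t_*$,
$$
\KK_\eps^lu_\eps^{\rm in}\to\KK_0^lu_0^{\rm in},\qquad
\bK_\eps^l(G^\eps\one_{\BB^\eps})\to0,\qquad
\bK_\eps^kG^\eps\to\bK_0^kG^0 .
$$
All these functions are bounded by $C^se^{-\beta|V|^2}$, so that they also converge for the norm $\|\cdot\|_1$. Gathering \eqref{eq:trunc} and \eqref{eq:serieslim}, we obtain
$$
\limsup_{\eps\to0}\|u_s^\eps-f^{\otimes s}\|_1\le2\,\|(\bK_0^kG^0)_s\|_1 .
$$

\smallskip\noindent
{\sl Step 3. Conclusion.} The right hand side tends to $0$ as $k\to\infty$, by Lemma~\ref{lem:series} and dominated convergence. Finally, $u_s^\eps(t_*,\cdot)$ is the density of the first $s$ particles on the event $\{t_*\le\zeta,\ t_*<t_\infty\}$. Hence $\|F_s^\eps(t_*)-u_s^\eps\|_1\le\PP(\zeta\le T)$, which tends to $0$ by \eqref{eq:zeta}.
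\end{proof}

\end{document}
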